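# Sharp bounds for the degree and the index of Fano varieties of Picard number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s_1,s_2,\ldots=2,3,7,43,\ldots$ be Sylvester's sequence. Nill conjectured that a Gorenstein canonical Fano variety of dimension $n\ge4$ has anticanonical degree at most $2(s_n-1)^2$. Wang conjectured that its Fano index is at most $s_{n+1}-1$. We prove both conjectures in every dimension for $\mathbb Q$-factorial varieties of Picard number one, and show that each bound is attained by exactly one such variety. We also find the optimal degree bound for klt singularities of any given Cartier index.

## 1. Introduction

We work over $\mathbb C$. A *Fano variety* is a normal projective variety $X$ with klt singularities and $-K_X$ ample. It is Gorenstein canonical exactly when $K_X$ is Cartier. Its *Fano index* $q(X)$ is the largest integer $q$ such that $-K_X\sim_{\mathbb Q}qA$ for a Weil divisor $A$.

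For an integer $g\ge1$ put
$$t_1=g,\qquad t_{k+1}=t_k(t_k+1),\qquad s_k=t_k+1 .$$
The $s_k$ are pairwise coprime, and
$$t_{k+1}=g\,s_1\cdots s_k,\qquad \frac g{s_1}+\dots+\frac g{s_k}=1-\frac g{t_{k+1}}. \tag{1.1}$$
For $g=1$ the $s_k$ form Sylvester's sequence, and $t_k=1,2,6,42,1806,\ldots$

### The conjectures and previous results

Take $g=1$, and let $X$ be a Gorenstein canonical Fano $n$-fold.

* **Nill's conjecture** [Ni, Conjecture 2.1]. If $n\geq 4$, then $(-K_X)^n\le 2t_n^2$, with equality only for $\mathbb P(2t_n/s_1,\dots,2t_n/s_{n-1},1,1)$.
* **Wang's conjecture** [Wa, §3]. One has $q(X)\le t_{n+1}$.

Nill's conjecture extends the Fano–Iskovskikh bound $(-K_X)^3\le72$, proved by Prokhorov [Pr]; see [JZZ] for non-Gorenstein canonical threefolds. The conjecture is known for toric varieties [Ni, AKN, BKN]. Beyond the toric case, the best result is due to Bie and Yu [BY], who proved it for $\mathbb Q$-factorial fourfolds of Picard number one. Their proof uses the bound $42$ for the Fano index of Gorenstein canonical threefolds.

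In arbitrary dimension the degree is bounded by Birkar's theorem [Bi]. Bie, Du and Yu [BDY] proved the bound $C_n\varepsilon^{-(2^n-n-1)}$ for $\varepsilon$-lc Fano varieties, with an unspecified constant $C_n$. For toric $\mathbb Q$-factorial varieties of Picard number one and given Cartier index, Bäuerle [Bä] found the sharp bound.

Wang's conjecture is known for weighted projective spaces [Ni], for surfaces [Wa], and for threefolds (a theorem of Liu; see [BY, §1]).

### Results

**Theorem A.** *Let $X$ be a $\mathbb Q$-factorial Fano variety of Picard number one and dimension $n\ge3$, with $gK_X$ Cartier. Assume $(n,g)\ne(3,1)$. Then*
$$(-K_X)^n\le \frac{2t_n^2}{g^{n+1}},$$
*with equality if and only if $X\cong\mathbb P(2t_n/s_1,\dots,2t_n/s_{n-1},1,1)$.*

In the excluded case the inequality is Prokhorov's theorem, and $\mathbb P(3,1,1,1)$ is a second extremal variety. For Gorenstein fivefolds the bound is $6\,523\,272$. For fixed $n$ and $g\to\infty$ it is asymptotic to $2g^{2^n-n-1}$.

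**Theorem B.** *Let $X$ be a $\mathbb Q$-factorial Gorenstein canonical Fano variety of Picard number one and dimension $n\ge2$, and take $g=1$. Then*
$$|\mathrm{Cl}(X)/\mathbb ZK_X|\cdot(-K_X)^n\le t_{n+1}^2\qquad\text{and}\qquad q(X)\le t_{n+1}.$$
*Equality holds in either inequality if and only if $X\cong\mathbb P(t_{n+1}/s_1,\dots,t_{n+1}/s_n,1)$.*

To my knowledge, Theorem A is new for all $n\ge5$ when $g=1$, and for all $n\ge3$ when $g\ge2$. Theorem B is new for all $n\ge4$.

The proofs rest on a sharp bound for the instability of the tangent sheaf. Let $\mu_1\ge\dots\ge\mu_n$ be the Harder–Narasimhan (HN) slopes of $T_X$ with respect to $-K_X$. They are repeated according to rank and normalized to have sum $1$.

**Theorem C.** *Let $X$ be a $\mathbb Q$-factorial Fano variety of Picard number one and dimension $n\ge 2$, with $gK_X$ Cartier. Then $\mu_n>0$, and*
$$\mu_1\cdots\mu_j\le g^j(\mu_{j+1}+\dots+\mu_n)\qquad(1\le j<n).$$
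*Consequently, every subsheaf $\mathcal F\subset T_X$ of rank $0<j<n$ satisfies*
$$c_1(\mathcal F)\cdot(-K_X)^{n-1}\le\Big(1-\frac g{t_{j+1}}\Big)(-K_X)^n .$$

For $g=1$ the constants are $\frac12,\frac56,\frac{41}{42},\frac{1805}{1806},\ldots$ The constant $\frac12$ appears in [LL], and $\frac{41}{42}$ appears for fourfolds in [BY].

We prove Theorems A and C under a weaker hypothesis. Let $\Gamma\subset\mathrm{Cl}(X)$ be the subgroup of classes that are $\mathbb Q$-linearly equivalent to a rational multiple of $K_X$. In place of "$\mathbb Q$-factorial of Picard number one" we need only:

> $(*)$ The first Chern class of each term of the HN filtration of $T_X$ lies in $\Gamma$.

By uniqueness of the HN filtration, $(*)$ holds whenever $\mathrm{Cl}(X)^G$ has rank one for some group $G$ of automorphisms. It also holds for the geometric generic fibre of a Mori fibre space, since the filtration descends to the generic fibre, whose class group has rank one. We do not prove the two conjectures for arbitrary Picard number.

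### Method

The starting point is an idea of Jie Liu [Liu]. One need not prove that $T_X$ is semistable. A destabilizing subsheaf is a foliation whose geometry bounds its slope, and that bound can be inserted in an inequality which tolerates instability. Liu applied this to the maximal destabilizing subsheaf and Langer's inequality. We apply it to every term of the HN filtration and to inequalities coming from jets.

If $S$ is the closure of a general leaf of the term of rank $j$, we prove
$$\frac{1}{g^j(\mu_{j+1}+\dots+\mu_n)}\ \le\ (-K_X)^j\cdot S\ \le\ \frac1{\mu_1\cdots\mu_j}. \tag{1.2}$$

The lower bound is an integrality statement. It extends, to all ranks and indices, arguments on general leaves from [AD, LL, BY].

Jets were used to bound degrees by Ran–Clemens [RC] and Lyu–Zhang [LZ], and with all HN slopes by Bie–Yu [BY]. Applied to a leaf, that method gives the upper bound in (1.2) with an extra factor $(1+1/j)^j$. Such a factor would be amplified doubly exponentially in the final bound. The main new step is to remove it, by lifting the foliation to a cone over $X$ and using sections of all degrees at once.

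The resulting inequalities have the same form as the product–sum inequalities for lattice simplices [Av]. No classification results or computer calculations are used.

## 2. Slopes and the cone

Throughout, $X$ is a Fano variety of dimension $n\ge2$. We put $L=-K_X$ and $V=L^n$, and assume that $gL$ is Cartier.

### Slopes

For a Weil divisor $D$ put $\deg D=D\cdot L^{n-1}/V$, so that $\deg L=1$. Degrees and slopes of torsion-free sheaves are normalized in the same way. The *slope sequence* of a sheaf is the nonincreasing list of its HN slopes, each repeated according to rank.

An open set is *big* if its complement has codimension at least two. Slopes depend only on the restriction to a big open set. We therefore work on a big open set $U\subset X_{\rm reg}$, shrunk so that the sheaves considered are vector bundles and the saturated subsheaves considered are subbundles. We use three standard facts [HL].

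* **(S1)** If a sheaf has a filtration with semistable quotients, then a subsheaf of rank $M$ has degree at most the sum of the $M$ largest slopes of these quotients, counted with multiplicity.
* **(S2)** Tensor products, symmetric powers and exterior powers of semistable sheaves are semistable.
* **(S3)** If $\mu_{\min}(\mathcal A)>\mu_{\max}(\mathcal B)$, then $\mathrm{Hom}(\mathcal A,\mathcal B)=0$.

Klt singularities are rational. So Kawamata–Viehweg vanishing and Hodge symmetry show that a resolution of a Fano variety has no nonzero holomorphic forms of positive degree. In particular, $\mathrm{Cl}(X)$ is finitely generated.

### The cone

The group $\Gamma$ has rank one. Put
$$\kappa=[\Gamma:\mathbb ZL]=|\Gamma_{\rm tors}|\cdot[\deg\Gamma:\mathbb Z],\qquad R=\bigoplus_{D\in\Gamma}H^0(X,D).$$
If $X$ is $\mathbb Q$-factorial of Picard number one, then $\Gamma=\mathrm{Cl}(X)$ and $R$ is the Cox ring [ADHL, Chapter 1].

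In general, write $\Gamma=\mathbb ZA\oplus\Gamma_{\rm tors}$ with $\deg A>0$. The group $\Gamma_{\rm tors}$ defines a connected abelian cover of $X$, étale in codimension one, and $R$ is the section ring of the pullback of $A$. Thus $R$ is a finitely generated normal domain of dimension $n+1$. Its homogeneous elements have nonnegative degree, and those of degree zero are constant.

Let $R_{\le m}$ be the span of the homogeneous elements of degree at most $m$. Summing asymptotic Riemann–Roch over the $\kappa$ cosets of $\mathbb ZL$ gives
$$\dim R_{\le m}=(\kappa V+o(1))\frac{m^{n+1}}{(n+1)!}. \tag{2.1}$$

The part $\widehat U$ of $\operatorname{Spec}R$ lying over $U$ is a big open set. It is a principal bundle over $U$ for the group $H=\operatorname{Spec}\mathbb C[\Gamma]$, so $H$-equivariant bundles on $\widehat U$ descend to $U$. The tangent bundle of $\widehat U$ descends to a bundle $\mathcal E$, with an exact sequence
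$$0\to\mathcal O\to\mathcal E\to T_X\to0 . \tag{2.2}$$
Here $\mathcal O$ is generated by the Euler field $\epsilon$, defined by $\epsilon(f)=(\deg f)f$ for homogeneous $f$. Local sections of $\mathcal E$ are $H$-invariant vector fields. Global sections of $\mathcal E(D)$ are homogeneous derivations of $R$ of class $D$.

### Foliations

A *foliation* in $T_X$ or in $\mathcal E$ is a saturated subsheaf closed under the Lie bracket. We allow the whole sheaf. A foliation in $\mathcal E$ defines an $H$-invariant foliation of $\widehat U$.

**Lemma 2.1.** *A term $\mathcal G$ of the HN filtration of $T_X$ or $\mathcal E$ with $\mu_{\min}(\mathcal G)>0$ is a foliation.*

*Proof.* The bracket induces a linear map from $\wedge^2\mathcal G$ to the quotient $\mathcal Q$ by $\mathcal G$. By (S2), all slopes of $\wedge^2\mathcal G$ are at least $2\mu_{\min}(\mathcal G)>\mu_{\max}(\mathcal Q)$. The map vanishes by (S3). ∎

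The next lemma is a form of Bott's partial connection.

**Lemma 2.2.** *Let $\mathcal F\subsetneq T_X$ be a foliation with $c_1(\mathcal F)\in\Gamma$ and $\deg\mathcal F\ne1$. Then there is a foliation $\widehat{\mathcal F}\subset\mathcal E$ that maps isomorphically onto $\mathcal F$ over $U$.*

*Proof.* Let $r$ be the corank of $\mathcal F$, and let $N=\det(T_X/\mathcal F)$. Then $N\in\Gamma$ and $\deg N\ne0$. The foliation is the kernel of a nowhere vanishing section of $\Omega^r_U\otimes N$. This section gives an $r$-form $\widehat\omega$ on $\widehat U$, homogeneous of class $N$.

Analytically locally over $U$, we have $\widehat\omega=u\,dz_1\wedge\dots\wedge dz_r$. Here the $z_i$ are first integrals of $\mathcal F$, and $u$ is nowhere zero and homogeneous of class $N$. Since $\epsilon(u)=(\deg N)u\ne0$, the forms $du,dz_1,\dots,dz_r$ are pointwise independent.

Hence the kernel of $d\widehat\omega=du\wedge dz_1\wedge\dots\wedge dz_r$ is an $H$-invariant integrable algebraic subbundle of rank $n-r$. It contains $\epsilon$ at no point, and it projects into $\mathcal F$. It descends to the required $\widehat{\mathcal F}$. ∎

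## 3. Upper bounds for the degree of a leaf

For positive numbers $b=(b_1,\dots,b_j)$, let $W_b(M)$ be the sum of the $M$ smallest of the numbers $b\cdot y$, where $y\in\mathbb Z_{\ge0}^j$, counted with multiplicity. Counting lattice points in a simplex shows that the $i$-th smallest is asymptotic to $(j!\,b_1\cdots b_j\,i)^{1/j}$. Therefore
$$W_b(M)\sim\frac j{j+1}\,(j!\,b_1\cdots b_j)^{1/j}M^{1+1/j}. \tag{3.1}$$

**Lemma 3.1.** *Let $\mathcal G$ be a foliation of rank $j$ with positive slope sequence $b$.*

1. *Suppose $\mathcal G\subset T_X$, and let $\Lambda\subset U$ be the germ of a leaf. If $f_1,\dots,f_M\in H^0(X,D)$ are linearly independent on $\Lambda$, then $W_b(M)\le M\deg D$.*
2. *Suppose $\mathcal G\subset\mathcal E$, and let $\Lambda\subset\widehat U$ be the germ of a leaf. If homogeneous elements $f_1,\dots,f_M\in R$ are linearly independent on $\Lambda$, then $W_b(M)\le\sum_i\deg f_i$.*

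*Proof.* We first prove (2). Consider the bundle on $\widehat U$ whose fibre at a point consists of the $k$-jets of functions on the leaf through that point. It is an algebraic quotient of the usual jet bundle, and it is $H$-equivariant. So it descends to a bundle $J$ on $U$, filtered with quotients $\mathrm{Sym}^l\mathcal G^*$ for $0\le l\le k$.

By (S2), the HN filtration of $\mathcal G$ refines this to a filtration with semistable quotients. Their slopes, with multiplicity, are the numbers $-b\cdot y$ with $y_1+\dots+y_j\le k$.

If $f_i$ has class $D_i$, its jet defines a map $\mathcal O(-D_i)\to J$. For large $k$, the $k$-jets of the $f_i$ at the base point of $\Lambda$ are linearly independent. Thus
$$\bigoplus_i\mathcal O(-D_i)\longrightarrow J$$
is injective on one fibre, and hence injective as a map of sheaves. By (S1), $-\sum\deg f_i\le-W_b(M)$.

For (1), let $J$ be the bundle on $U$ of leafwise $k$-jets of sections of $\mathcal O(D)$, tensored with $\mathcal O(-D)$. It has the same kind of filtration, and the same argument applies with all $D_i=D$. ∎

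**Corollary 3.2.** *In the situation of Lemma 3.1(2), suppose that $\dim (R_{\le m}|_\Lambda)\ge(c+o(1))m^j/j!$ for some $c>0$. Then $c\,b_1\cdots b_j\le1$.*

*Proof.* Choose homogeneous $f_1,f_2,\dots$ of nondecreasing degree such that, for every $m$, those of degree at most $m$ restrict to a basis of $R_{\le m}|_\Lambda$. Then $\deg f_i\le(1+o(1))(j!\,i/c)^{1/j}$. So
$$\sum_{i\le M}\deg f_i\le(1+o(1))\frac j{j+1}(j!/c)^{1/j}M^{1+1/j}.$$
Compare this with (3.1) using Lemma 3.1(2). ∎

For an algebraically integrable foliation $\mathcal F\subset T_X$ of rank $j$, put
$$v(\mathcal F)=L^j\cdot S,$$
where $S$ is the closure of a general leaf. In particular $v(T_X)=V$.

**Proposition 3.3.** *Let $\mathcal F\subset T_X$ be a foliation of rank $j$ with positive slope sequence $b$.*

1. *$\mathcal F$ is algebraically integrable, and $v(\mathcal F)\le(1+1/j)^j/(b_1\cdots b_j)$.*
2. *If $c_1(\mathcal F)\in\Gamma$ and $\deg\mathcal F\neq1$, then $v(\mathcal F)\le1/(b_1\cdots b_j)$.*

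Algebraicity in (1) is due to Bogomolov–McQuillan and Bost [BM, Bo]. The case $\mathcal F=T_X$ of (1) is the jet estimate of [BY].

*Proof.* Let $\Lambda\subset U$ be the germ of a leaf, let $S$ be its Zariski closure, and put $d=\dim S\ge j$. A section vanishes on $\Lambda$ if and only if it vanishes on $S$. So, for $m$ divisible by $g$,
$$h(m):=\dim \big(H^0(X,mL)|_\Lambda\big)\sim (L^d\cdot S)\,\frac{m^d}{d!}. \tag{3.2}$$
Lemma 3.1(1) and (3.1) give
$$\frac j{j+1}\big(j!\,b_1\cdots b_j\,h(m)\big)^{1/j}\le(1+o(1))\,m .$$
This forces $d=j$ and proves (1).

For (2), let $\widehat{\mathcal F}$ be the lift given by Lemma 2.2. It also has slope sequence $b$. A germ $\widehat\Lambda$ of one of its leaves maps isomorphically onto $\Lambda$. A homogeneous element of $R$ vanishes on $\widehat\Lambda$ if and only if the corresponding section vanishes on $\Lambda$. Hence $\dim (R_{\le m}|_{\widehat\Lambda})\ge h(g\lfloor m/g\rfloor)$. Apply Corollary 3.2 with $c=L^j\cdot S$. ∎

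## 4. A lower bound for the degree of a leaf

**Lemma 4.1.** *Let $K$ be a function field of transcendence degree $n$ over $\mathbb C$. Let $\nu$ be a divisorial valuation of $K$, with valuation ring $\mathcal O_\nu$ and residue field $k$. Let $A\subset\mathcal O_\nu$ be a $\mathbb C$-subalgebra with fraction field $K$, whose image in $k$ has transcendence degree at most $n-2$.*

*Let $\xi$ be a $\mathbb C$-derivation of $K$ with $\xi(A)\subset A$. Suppose that $\xi$ kills $n-1$ elements of $\mathcal O_\nu$ whose residues are algebraically independent. Then $\nu(\xi f)\ge\nu(f)$ for all $f\in K$.*

*Proof.* By Hensel's lemma we may write the completion of $\mathcal O_\nu$ as $k[[u]]$, with a coefficient field containing the given $n-1$ elements. Since $\mathcal O_\nu$ is essentially of finite type, $\xi$ is continuous and extends to $k((u))$. It kills $k$, which is algebraic over the field generated by those elements. So $\xi=\phi\,d/du$ with $\phi\in k((u))$, and it suffices to show that $\operatorname{ord}_u\phi\ge1$.

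Suppose $\operatorname{ord}_u\phi\le0$. Then $\xi$ strictly lowers the order of every nonzero series of positive order. Also, integrating $1/\phi$ gives $w\in uk[[u]]$ with $\xi w=1$.

Let $k_0\subset k$ be the field generated by the residues of elements of $A$. For $f\in A$, let $c_i\in k_0$ be the residue of $\xi^if$, and put
$$f'=f-\sum_{i\ge0}c_i\,\frac{w^i}{i!}.$$
Then $\xi^if'\in uk[[u]]$ for all $i\ge0$. As $\xi$ lowers positive orders, this forces $f'=0$.

Thus $A\subset k_0[[w]]$, so $K\subset k_0((w))$, and therefore $k=k_0$. This is impossible, because $k$ has transcendence degree $n-1$. ∎

We use the family of leaves of an algebraically integrable foliation [AD, Lemma 3.2]. After normalization, it consists of normal projective varieties $Y,Z$ and surjective morphisms
$$\pi:Y\to Z,\qquad e:Y\to X .$$
The morphism $e$ is birational, and $(\pi,e):Y\to Z\times X$ is finite. A general fibre of $\pi$ maps birationally onto the closure of a general leaf.

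**Proposition 4.2.** *Let $\mathcal F\subset T_X$ be an algebraically integrable foliation of rank $0<j<n$ with $c_1(\mathcal F)\in\Gamma$. Put $\sigma=1-\deg\mathcal F$. Then*
$$\sigma\, v(\mathcal F)\ge g^{-j}.$$

*Proof.* Put $r=n-j$. Choose a transcendence basis $z_1,\dots,z_r$ of $\mathbb C(Z)$, and let $\omega=dz_1\wedge\dots\wedge dz_r$. Let $B$ be the divisor of zeros and poles of $\omega$ on $X$. Since $\omega$ is a rational section of $\det(T_X/\mathcal F)^*$, we have $B\sim_{\mathbb Q}-\sigma L$. In particular, $B$ is $\mathbb Q$-Cartier.

*Step 1: $\sigma\ne0$.* Suppose $\sigma=0$. Then $lB=\operatorname{div}\varphi$ for some $l>0$ and some rational function $\varphi$. Let $X'$ be the normalization of $X$ in $\mathbb C(X)(\psi)$, where $\psi^l=\varphi$. The map $X'\to X$ is étale in codimension one, so $X'$ is a Fano variety.

The nonzero $r$-form $\omega/\psi$ is regular on $X'_{\rm reg}$. On a klt variety, such a form extends to any resolution [GKKP, Theorem 1.4]. This contradicts the vanishing recalled in Section 2.

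*Step 2: the horizontal coefficients of $e^*B$.* Let $P\subset Y$ be a prime divisor dominating $Z$, and put $c_P=-\operatorname{ord}_P(e^*B)$. The residues of the $z_i$ in $\mathbb C(P)$ are algebraically independent, so $\omega$ has order zero along $P$. Hence $c_P=0$ if $P$ is not $e$-exceptional.

Suppose that $P$ is exceptional, and let $a_P$ be its log discrepancy. We claim that
$$c_P\ge a_P\ge1/g. \tag{4.1}$$
The second inequality holds because $X$ is klt and $gK_X$ is Cartier.

For the first, let $X_0$ be an affine neighbourhood of the generic point of $e(P)$. The map $P\to Z\times X$ is finite. So we can choose $h_2,\dots,h_j\in\mathcal O(X_0)$ such that the residues of $h_2,\dots,h_j,z_1,\dots,z_r$ form a transcendence basis of $\mathbb C(P)$. Let $\tau$ be a uniformizer at $P$. Then
$$\eta=d\tau\wedge dh_2\wedge\dots\wedge dh_j\wedge\omega$$
has order zero along $P$. Taking $K_X=\operatorname{div}_X\eta$, we obtain $a_P=1-\operatorname{ord}_P(e^*K_X)$.

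Shrink $X_0$ so that $l(B-K_X)=\operatorname{div}\varphi$ on $X_0$, for some $l>0$ and some $\varphi$. Let $X_0'$ be the normalization of $X_0$ in $K=\mathbb C(X)(\psi)$, where $\psi^l=\varphi$. It is étale over $X_0$ in codimension one. Define a derivation $\xi$ of $K$ by
$$df\wedge dh_2\wedge\dots\wedge dh_j\wedge\omega=\xi(f)\,\psi\,\eta .$$

On $X_0'$ the forms $\omega$ and $\psi\eta$ have the same divisor. So for $f\in\mathcal O(X_0')$ the function $\xi(f)$ is regular in codimension one, and hence regular. Moreover, $\xi$ kills the $h_i$ and the $z_i$, and $\xi(\tau)=1/\psi$.

Let $\nu$ be an extension of $\operatorname{ord}_P$ to $K$, so that $\nu(\tau)=1$. Its centre on $X_0'$ has dimension $\dim e(P)\le n-2$. Lemma 4.1, with $A=\mathcal O(X_0')$, gives
$$1\le\nu(\xi\tau)=-\nu(\psi)=-\operatorname{ord}_Pe^*(B-K_X)=c_P+1-a_P .$$
This proves (4.1).

*Step 3: restriction to a general fibre.* Let $F$ be a general fibre of $\pi$. It misses the components of $e^*B$ that do not dominate $Z$, and it meets $Y_{\rm sing}$ in codimension at least two. Therefore
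$$\sigma\,v(\mathcal F)=\sum_Pc_P\,(e^*L)^{j-1}\cdot P|_F ,$$
where $P$ runs over the exceptional prime divisors dominating $Z$.

Each $P|_F$ is a nonzero effective integral cycle, and $g\,e^*L$ is Cartier and ample on $F$. So each term is at least $g^{-1}g^{-(j-1)}$. The sum is nonempty by Step 1. ∎

## 5. The slope inequalities and the degree bound

The following lemma is a variant of a classical result on unit fractions [IK, So]. We include a proof.

**Lemma 5.1.** *Let $N\ge2$, and let $x_1\ge\dots\ge x_N>0$ have sum $1$. Suppose that $x_1\cdots x_j\le g^j(1-x_1-\dots-x_j)$ for $1\le j<N$. Then:*

1. *$x_1+\dots+x_j\le1-g/t_{j+1}$ for $j<N$.*
2. *$x_1\cdots x_N\ge g^{N+1}/t_N^2$, with equality only for $x=(g/s_1,\dots,g/s_{N-1},g/t_N)$.*
3. *If $x_{N-1}=x_N$, then $x_1\cdots x_N\ge g^{N+1}/(4t_{N-1}^3)$.*

*Proof.* For positive $y_1,\dots,y_k$ put $d_j=\sum_{i\le j}(y_i-x_i)$. The inequality $\log a\le a-1$ and summation by parts give
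$$\log\frac{y_1\cdots y_k}{x_1\cdots x_k}\le\sum_{i\le k}\frac{y_i-x_i}{x_i}=\frac{d_k}{x_k}-\sum_{j<k}d_j\Big(\frac1{x_{j+1}}-\frac1{x_j}\Big). \tag{5.1}$$
The inequality is strict unless $y_i=x_i$ for all $i\le k$.

(1) Take $y_i=g/s_i$, and suppose that $k<N$ is the first index with $d_k<0$. Then the right side of (5.1) is negative. Using (1.1), we get the contradiction
$$\prod_{i\le k}y_i<\prod_{i\le k}x_i\le g^k\Big(1-\sum_{i\le k}x_i\Big)<g^k\Big(1-\sum_{i\le k}y_i\Big)=\prod_{i\le k}y_i .$$

(2) Take $k=N$ and $y=(g/s_1,\dots,g/s_{N-1},g/t_N)$. Then $d_N=0$, and all $d_j\ge0$ by (1). Apply (5.1).

(3) Take $k=N$ and $y=\big(g/s_1,\dots,g/s_{N-2},\,g/(2t_{N-1}),\,g/(2t_{N-1})\big)$. Then $d_N=0$, and $d_j\ge0$ for $j\le N-2$. The coefficient of $d_{N-1}$ in (5.1) is zero, so (5.1) gives the claim. ∎

**Proof of Theorem C, assuming $(*)$.** Let $j\ge1$ be the number of positive $\mu_i$, and suppose $j<n$. The HN term of rank $j$ is an algebraically integrable foliation, by Lemma 2.1 and Proposition 3.3(1). Its degree is at least $1$, which contradicts Proposition 4.2. So all $\mu_i$ are positive.

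Now fix any $j<n$. If $\mu_j>\mu_{j+1}$, there is an HN term $\mathcal F_j$ of rank $j$. Propositions 4.2 and 3.3(2) applied to $\mathcal F_j$ give (1.2), and hence the required inequality. If $\mu_j=\mu_{j+1}$, then $\mu_1\cdots\mu_j\le\mu_j=\mu_{j+1}$, so the inequality is trivial.

The last assertion follows from (S1) and Lemma 5.1(1). ∎

**Proof of the inequality in Theorem A, assuming $(*)$.** By Theorem C, Lemma 5.1 applies to $(\mu_1,\dots,\mu_n)$.

*Case 1: $\mu_{n-1}=\mu_n$.* Put $t=t_{n-1}$. The assumptions on $(n,g)$ give $t\ge6$. Proposition 3.3(1) for $T_X$ and Lemma 5.1(3) give
$$V\le\Big(1+\frac1n\Big)^n\frac{4t^3}{g^{n+1}}<\frac{12t^3}{g^{n+1}}<\frac{2t^2(t+1)^2}{g^{n+1}}=\frac{2t_n^2}{g^{n+1}}.$$

*Case 2: $\mu_{n-1}>\mu_n$.* The leaves of $\mathcal F_{n-1}$ are parametrized by a curve $Z$. A resolution of $X$ has no nonzero holomorphic $1$-forms, so $Z\cong\mathbb P^1$.

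Choose a coordinate $z$ on $Z$ such that $0$ and $\infty$ are general points. Then $\operatorname{div}_Xz=S_0-S_\infty$, where $S_0$ and $S_\infty$ are distinct closures of general leaves. We have
$$\operatorname{div}_X(dz)\ge-2S_\infty,\qquad \deg\operatorname{div}_X(dz)=-\mu_n .$$
Thus $\deg S_\infty\ge\mu_n/2$. Also $v(\mathcal F_{n-1})=V\deg S_\infty$. By (1.2) and Lemma 5.1(2),
$$V\le\frac{2\,v(\mathcal F_{n-1})}{\mu_n}\le\frac2{\mu_1\cdots\mu_n}\le\frac{2t_n^2}{g^{n+1}}. \tag{5.2}$$
This proves the inequality. ∎

## 6. The equality case

We show that leaves of the largest possible degree split polynomial variables off $R$.

**Lemma 6.1.** *Let $0=\mathcal G_0\subset\mathcal G_1\subset\dots\subset\mathcal G_l\subset\mathcal E$ be foliations with $\operatorname{rk}\mathcal G_j=j$ and $c_1(\mathcal G_j)\in\Gamma$. Suppose that for $1\le j\le l$:*

* *$b_j:=\deg\mathcal G_j-\deg\mathcal G_{j-1}$ is positive;*
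* *$\mathcal G_j$ maps generically isomorphically onto an algebraically integrable foliation $\mathcal F_j\subset T_X$ with $v(\mathcal F_j)=1/(b_1\cdots b_j)$.*

*Then $R=R'[x_1,\dots,x_l]$ is a polynomial ring over a graded subalgebra $R'$, with $x_j$ homogeneous of degree $b_j$.*

*Proof.* Let $G_j=\bigoplus_{D\in\Gamma}H^0(U,\mathcal G_j(D))$ be the module of derivations of $R$ tangent to $\mathcal G_j$. We prove by induction on $j$ that
$$R=R^{(j)}[x_1,\dots,x_j],\qquad G_j=\bigoplus_{i\le j}R\,\partial_i .$$
Here $R^{(j)}$ is a graded subalgebra, $x_i$ is homogeneous of degree $b_i$, and $\partial_i=\partial/\partial x_i$. The case $j=0$ is trivial. Assume the statement for $j-1$.

We have $G_j=G_{j-1}\oplus M$, where $M$ consists of the elements of $G_j$ that kill $x_1,\dots,x_{j-1}$. The module $M$ corresponds to a line bundle on $U$ of class $c_1(\mathcal G_j)-c_1(\mathcal G_{j-1})\in\Gamma$. Hence $M=R\delta$, with $\delta$ homogeneous of degree $-b_j$.

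For $i<j$, the bracket $[\partial_i,\delta]$ lies in $M$ and has degree less than $-b_j$, so it is zero. Thus $\delta$ preserves $R^{(j-1)}$. It is locally nilpotent because its degree is negative.

For nonzero $f$, let $\lambda(f)$ be the largest $k$ with $\delta^kf\ne0$. The algebra $R^{(j-1)}$ is a quotient of $R$, so it is generated by finitely many homogeneous elements of positive degree. Let $c$ be the maximum of $\lambda(f)/\deg f$ over these generators. Then $c\le1/b_j$. By the Leibniz rule, $\lambda(f)\le c\deg f$ for all nonzero homogeneous $f\in R^{(j-1)}$.

Let $f\in R$ be homogeneous of degree $m$. It follows that $\partial_1^{y_1}\cdots\partial_{j-1}^{y_{j-1}}\delta^{y_j}f=0$ unless
$$\sum_{i<j}b_iy_i\le m\qquad\text{and}\qquad y_j\le c\Big(m-\sum_{i<j}b_iy_i\Big).$$
The number of such $y\in\mathbb Z_{\ge0}^j$ is $\big(c/(b_1\cdots b_{j-1})+o(1)\big)m^j/j!$.

The values of these derivatives at a general point of $\widehat U$ determine $f$ on the leaf germ of $\mathcal G_j$ through that point. This germ maps isomorphically onto the germ of a general leaf of $\mathcal F_j$. By (3.2), we obtain $v(\mathcal F_j)\le c/(b_1\cdots b_{j-1})$. The hypothesis on $v(\mathcal F_j)$ now forces $c=1/b_j$.

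So some generator $f$ has $k:=\lambda(f)=\deg f/b_j\ge1$. Then $\delta^kf$ has degree zero, and is a nonzero constant. The element
$$x_j=\delta^{k-1}f/\delta^kf\in R^{(j-1)}$$
is homogeneous of degree $b_j$ and satisfies $\delta x_j=1$.

Let $R^{(j)}=R^{(j-1)}\cap\ker\delta$. Taylor's formula for the locally nilpotent derivation $\delta$ gives $R^{(j-1)}=R^{(j)}[x_j]$ and $\delta=\partial/\partial x_j$. This completes the induction. ∎

**Lemma 6.2.** *Suppose that $R$ is a polynomial ring on homogeneous elements of degrees $b_1,\dots,b_{n+1}$, and that $V=1/(b_1\cdots b_n)$. Then $X\cong\mathbb P(b_1/b_{n+1},\dots,b_n/b_{n+1},1)$.*

*Proof.* By (2.1), $\kappa V=1/(b_1\cdots b_{n+1})$, so $\kappa=1/b_{n+1}$. Now $b_{n+1}\in\deg\Gamma$ and $\kappa=|\Gamma_{\rm tors}|\,[\deg\Gamma:\mathbb Z]$. Hence $\Gamma$ is torsion-free, and is generated by an ample class of degree $b_{n+1}$. The ring $R$ is the section ring of this class, so $X=\operatorname{Proj}R$. ∎

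**End of the proof of Theorem A.** Suppose $V=2t_n^2/g^{n+1}$. Then we are in Case 2, and equality holds throughout (5.2). Thus
$$(\mu_1,\dots,\mu_n)=(g/s_1,\dots,g/s_{n-1},g/t_n),\qquad \operatorname{div}_X(dz)=-2S_\infty .$$
These slopes are distinct, so the HN filtration has a term $\mathcal F_j$ of every rank. By (1.1), the two ends of (1.2) agree. Hence $v(\mathcal F_j)=1/(\mu_1\cdots\mu_j)$ for $j<n$.

For $j<n$, let $\widehat{\mathcal F}_j$ be the lift given by Lemma 2.2. Any two lifts of $\mathcal F_j$ to $\mathcal E$ differ by a map $\mathcal F_j\to\mathcal O$, which vanishes by (S3). So the $\widehat{\mathcal F}_j$ are nested. Lemma 6.1 gives
$$R=R'[x_1,\dots,x_{n-1}],\qquad \deg x_j=\mu_j,\qquad\dim R'=2 .$$

Since $\operatorname{div}_X(dz)=-2S_\infty$, the class of $S_0\sim S_\infty$ lies in $\Gamma$ and has degree $\mu_n/2$. Let $y_0,y_1\in R$ be equations of $S_0$ and $S_\infty$. Their degree is smaller than that of every $x_j$, so they lie in $R'$. Their common zero set in $\operatorname{Spec}R$ has codimension two, so $R'/(y_0,y_1)$ is finite-dimensional. Therefore
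$$(x_1,\dots,x_{n-1},y_0,y_1):\operatorname{Spec}R\to\mathbb A^{n+1}$$
is finite and surjective.

Let $D$ be the sum of the classes of these $n+1$ elements, so that $\deg D=1$. The Jacobian $dx_1\wedge\dots\wedge dx_{n-1}\wedge dy_0\wedge dy_1$ is a nonzero section of $\det\mathcal E^*\otimes\mathcal O(D)=\mathcal O(K_X+D)$. This class has degree zero, so the Jacobian has no zeros in codimension one.

By purity of the branch locus the map is étale. It is then an isomorphism, since $\mathbb A^{n+1}$ is simply connected. Lemma 6.2 gives $X\cong\mathbb P(2t_n/s_1,\dots,2t_n/s_{n-1},1,1)$.

Conversely, this weighted projective space is well formed, $\mathbb Q$-factorial and klt, and has Picard number one. By (1.1), its weights have sum $2t_n/g$. They all divide $2t_n$, so $gK_X$ is Cartier. Its degree is
$$\Big(\frac{2t_n}g\Big)^n\frac{s_1\cdots s_{n-1}}{(2t_n)^{n-1}}=\frac{2t_n^2}{g^{n+1}}.$$
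This completes the proof. ∎

On this variety, the fields $\partial/\partial x_1,\dots,\partial/\partial x_j$ span a subsheaf of $T_X$ of degree $1-g/t_{j+1}$. So the last bound in Theorem C is sharp in every rank.

## 7. Proof of Theorem B

Here $g=1$ and $\Gamma=\mathrm{Cl}(X)$, so $\kappa=|\mathrm{Cl}(X)/\mathbb ZK_X|$. Let $\beta_1\ge\dots\ge\beta_{n+1}$ be the slope sequence of $\mathcal E$. Its sum is $1$.

*Step 1: $\beta_{n+1}>0$.* Let $\mathcal Q$ be the last HN quotient of $\mathcal E$, and suppose $\deg\mathcal Q\le0$. Let $\mathcal Q'\subset\mathcal Q$ be the saturation of the image of $\mathcal O$, so that $\deg\mathcal Q'\ge0$. Then $\mathcal Q/\mathcal Q'$ is a torsion-free quotient of $T_X$ of degree at most zero. It vanishes because $\mu_n>0$.

Thus $\mathcal Q$ has rank one and degree zero, and $\mathcal O\to\mathcal Q$ is an isomorphism over $U$. So (2.2) splits. A splitting is a connection on the principal bundle $\widehat U\to U$, and it induces an algebraic connection on $\mathcal O_U(L)$. This is impossible, because $U$ contains a smooth complete curve, on which $L$ has positive degree.

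*Step 2: the bound on the cone.* Apply Corollary 3.2 to $\mathcal G=\mathcal E$, whose leaf germs are open in $\widehat U$. By (2.1),
$$\kappa V\le\frac1{\beta_1\cdots\beta_{n+1}}. \tag{7.1}$$

*Step 3: the HN terms of $\mathcal E$.* Let $\mathcal G$ be an HN term of $\mathcal E$ of rank $1\le j\le n$. It is a foliation by Lemma 2.1. Let $\mathcal F$ be the saturation of its image in $T_X$. Since $\mathcal G$ has positive degree, it is not contained in $\mathcal O$. So $\mathcal F$ is a nonzero foliation with $\mu_{\min}(\mathcal F)\ge\beta_j>0$.

We claim that $\mathcal G\to\mathcal F$ is generically an isomorphism, and that
$$\frac1{\beta_{j+1}+\dots+\beta_{n+1}}\le v(\mathcal F)\le\frac1{\beta_1\cdots\beta_j}. \tag{7.2}$$

Suppose first that $\mathcal F\ne T_X$. Then $\deg\mathcal F<1$ by Theorem C, so Lemma 2.2 gives a lift $\widehat{\mathcal F}$. By (S3), the map $\widehat{\mathcal F}\to\mathcal E/\mathcal G$ vanishes. Therefore
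$$\mathcal G=\widehat{\mathcal F}\oplus(\mathcal G\cap\mathcal O).$$
The second summand is a quotient of $\mathcal G$ of degree at most zero, so it is zero. Thus $\mathcal F\cong\mathcal G$ has slope sequence $(\beta_1,\dots,\beta_j)$. Now (7.2) follows from Propositions 4.2 and 3.3(2).

Suppose next that $\mathcal F=T_X$. Then $j=n$, the map $\mathcal G\to T_X$ is generically an isomorphism, and $v(\mathcal F)=V$. The number $\beta_{n+1}$ is the degree of the Weil divisor class $D=c_1(\mathcal E/\mathcal G)$. Since $L$ is Cartier, $\beta_{n+1}V=D\cdot L^{n-1}$ is a positive integer. This gives the first inequality of (7.2). Also $\kappa\beta_{n+1}\ge1$, so (7.1) gives the second.

*Step 4: the inequalities.* We have $\beta_1\cdots\beta_j\le\beta_{j+1}+\dots+\beta_{n+1}$ for all $j\le n$. This follows from (7.2) if $\beta_j>\beta_{j+1}$, and is trivial otherwise. Lemma 5.1(2) with $N=n+1$, together with (7.1), gives
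$$\kappa V\le t_{n+1}^2 .$$

Write $L\sim_{\mathbb Q}qA$ with $q=q(X)$. Then $1/q\in\deg\Gamma$, so $q\le\kappa$. Also $V/q=A\cdot L^{n-1}$ is a positive integer, so $q\le V$. Hence $q^2\le\kappa V\le t_{n+1}^2$.

*Step 5: equality.* Put $t=t_{n+1}$. If $q=t$, then $\kappa V=t^2$, so we may assume the latter. Lemma 5.1(2) gives
$$(\beta_1,\dots,\beta_{n+1})=(1/s_1,\dots,1/s_n,1/t).$$
These numbers are distinct because $n\ge2$. By (1.1), the two ends of (7.2) agree for every $j\le n$. In particular, $V=1/(\beta_1\cdots\beta_n)$.

Lemma 6.1 gives $R=R'[x_1,\dots,x_n]$ with $\deg x_j=1/s_j$. The ring $R'$ is a finitely generated, positively graded normal domain of dimension one. It is therefore regular, and so $R'=\mathbb C[y]$ with $y$ homogeneous. By (2.1) and $\kappa V=t^2$, we have $\deg y=1/t$. Lemma 6.2 gives $X\cong\mathbb P(t/s_1,\dots,t/s_n,1)$.

Conversely, this weighted projective space is well formed. Its weights have sum $t$ and all divide $t$, so it is Gorenstein. It satisfies $q=\kappa=V=t$. ∎
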